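# ON QUANTUM LEARNING OF DEFINABLE SETS OVER FINITE FIELDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** A first-order formula in the language of rings, with parameters in $\mathbb F_q$, defines a subset of $\mathbb F_q^m$. We show that for every fixed formula a quantum computer can learn this subset from its membership oracle. The algorithm makes a bounded number of queries, runs in time polynomial in $\log q$, and returns parameters which define the same set up to $O(q^{m-1})$ points. There is no restriction on the characteristic. On a line, the set is governed by a Galois cover which may be non-abelian and wildly ramified. A chain of Fourier transforms relates the coefficients of an $L$-function of this cover to the newform given by Lafforgue's theorem, whose level is then found as a period. The wild ramification is recovered by stationary phase, and the cover from its ramification.

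## Introduction

In [vDHI], van Dam, Hallgren and Ip gave a quantum algorithm which finds an unknown $b\in\mathbb F_q$, in time polynomial in $\log q$, from an oracle telling whether $x+b$ is a square. These answers had been proposed as pseudorandom bits by Damgård [Da], and no classical algorithm of this speed is known. Russell and Shparlinski [RS] replaced $x+b$ by an unknown polynomial of fixed degree. They showed that a bounded number of quantum queries determines it, but had no efficient way to extract it. The search for efficient algorithms for hidden nonlinear structures was taken up by Childs, Schulman and Vazirani [CSV]; see the survey [CvD].

For the problem of [RS], the literature contains classical algorithms whose time is a power of $q$ [Kal, Ko], and a recent quantum algorithm for quadratics over prime fields with time $2^{O(\sqrt{\log q})}$ [Se]. Decker, Draisma and Wocjan [DDW] obtained polynomial time for a different oracle, whose level sets are the translates of the graph of a polynomial.

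One would like to know which algebraic conditions, besides being a square, can be learned in this way. The oracle might tell whether $x$ is a value of an unknown quintic, whether an unknown $G(x,z)$ is irreducible in $z$, or whether an unknown system of equations depending on $x$ is solvable. Each such condition is a first-order formula $\varphi(x;b)$ with hidden parameters $b$. Learning such formulas in time polylogarithmic in the size of the underlying structure was studied by Grohe and Ritzert [GR], in a classical access model. They treat structures of polylogarithmic degree, which excludes fields.

Our main result, Theorem 5.3, solves this problem over finite fields for every formula. Given the oracle for $\{x\in\mathbb F_q^m:\varphi(x;b)\}$, we find $b'$ such that $\varphi(x;b')$ and $\varphi(x;b)$ agree outside $O(q^{m-1})$ points. We use $O(1)$ queries and time $O((\log q)^C)$, where $C$ is absolute and the implied constants depend only on $\varphi$. The error term cannot be improved (Remark 5.5). We make no claim of polynomial dependence on the size of $\varphi$, and our algorithm needs queries in superposition.

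The problems of [vDHI] and [RS] concern tame cyclic covers of the line. Two things change in general. First, the cover need not be abelian, so the oracle is not a character. We use the Langlands correspondence [Laf] to produce a periodic function from it. Second, a wildly ramified cover can move in a family while its branch points stay fixed. We therefore have to find the local field extensions as well.

Section 1 recalls how definable sets are described by covers. Section 2 turns the Fourier expansion of cusp forms on $GL(r)$ into a quantum circuit, which Section 3 uses to find conductors. Section 4 treats wild ramification. In Section 5 we recover the set, first in one variable and then in general.

## 1. Definable sets and Galois covers

The field $\mathbb F_q$, of characteristic $p$, is given as $\mathbb F_p[X]$ modulo an irreducible polynomial. The oracle for $A\subset \mathbb F_q^m$ is the unitary $|x,z\rangle\mapsto|x,z\oplus 1_A(x)\rangle$. We put $\psi(a)=\exp(2\pi i\,\mathrm{Tr}(a)/p)$.

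A quantity is **bounded** if it is bounded in terms of the formulas and constants fixed in the statement at hand. All $O$-constants are bounded. A positive quantity is **noticeable** if its inverse is bounded. An algorithm is **fast** if it makes boundedly many queries and runs in time $O((\log q)^C)$ with $C$ absolute. We assume that $q$ exceeds a bounded threshold, since smaller fields can be handled by exhaustion.

Until the last step we only ask for noticeable probability of success. An algorithm may therefore **guess** among boundedly many possibilities, and may chain boundedly many such steps. It is stopped when it exceeds the bounds valid for a successful run.

Polynomials of bounded degree, in one or two variables and over extensions of $\mathbb F_q$ of bounded degree, can be factored fast. A bounded-error subroutine with a unique output can be run in superposition without leaving garbage [BBBV]. The Fourier transform on $\mathbb F_q$ has a fast circuit [vDHI]. The errors in these operations can be made to tend to $0$ as $q\to\infty$, and we ignore them.

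For a formula $\varphi(x;y)$ in the language of rings, with $x=(x_1,\dots,x_m)$, write $\varphi(\mathbb F_q;b)=\{x\in\mathbb F_q^m:\varphi(x;b)\}$. We need two results from model theory.

**(1.1)** (Kiefe [Ki]) *In all sufficiently large finite fields, $\varphi$ is equivalent to a fixed Boolean combination of formulas $\exists z\ g(x,y,z)=0$, where $g$ is an integer polynomial and $z$ a single variable.*

**(1.2)** (Chatzidakis–van den Dries–Macintyre [CDM]) *There is a finite set of pairs $(d,\kappa)$, with $d\in\{0,\dots,m\}$ and $\kappa>0$, such that every nonempty $\varphi(\mathbb F_q;b)$ has $\kappa q^d+O(q^{d-1/2})$ points for one of these pairs. The set of $b$ for which a given pair occurs is defined by a formula independent of $q$.*

Apply (1.2) to the symmetric difference of two subsets of $\mathbb F_q^m$ defined by fixed formulas. Either it has noticeable density, or it has $O(q^{m-1})$ points. In the second case we call the sets **close**. This is an equivalence relation, and it is a first-order condition on the parameters.

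Let $k=\overline{\mathbb F}_q$ and $K=\mathbb F_q(x)$. By a **cover** we mean a finite Galois extension $L/k(x)$ which is normal over $K$. Put $\Gamma=\mathrm{Gal}(L/k(x))$, and let $\Gamma^1\subset\mathrm{Gal}(L/K)$ be the coset which induces the geometric Frobenius on $k$. A class function on $\Gamma^1$ is one invariant under conjugation by $\Gamma$. Each unramified $a\in\mathbb F_q$ has a Frobenius class $\mathrm{Fr}_a\subset\Gamma^1$.

A cover is bounded if its degree and genus are. By Castelnuovo's inequality, composita, Galois closures and pullbacks by rational functions of bounded degree preserve boundedness. A bounded cover has boundedly many branch points, and the irreducible representations of $\Gamma$ have Artin conductors of bounded degree. For such a cover and a bounded class function $c$, Chebotarev's theorem [FJ, Ch. 6] gives
$$\sum_a c(\mathrm{Fr}_a)=\frac{q}{|\Gamma|}\sum_{\sigma\in\Gamma^1}c(\sigma)+O(q^{1/2}).\tag{1.3}$$

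**(1.4) Lemma.** *Let $m=1$ and $A=\varphi(\mathbb F_q;b)$. There are a bounded cover $L$, a class function $c:\Gamma^1\to\{0,1\}$ and a bounded set $Z\subset \mathbb F_q$ such that $1_A(a)=c(\mathrm{Fr}_a)$ for $a\notin Z$. Given $b$, one can compute $Z$ fast.*

**Proof.** Factor the nonzero polynomials $g(x,b,z)$ of (1.1). Put in $Z$ the roots of the factors which do not involve $z$. Write every other irreducible factor as $g_0(x,z^{p^e})$ with $g_0$ separable in $z$. Replacing it by $g_0(x,z)$ does not affect the existence of a root in $\mathbb F_q$. Add to $Z$ the zeros of the leading coefficients and discriminants of the $g_0$, and let $L$ be their splitting field over $k(x)$. For $a\notin Z$, the polynomial $g_0(a,z)$ has a root in $\mathbb F_q$ exactly when $\mathrm{Fr}_a$ fixes a root of $g_0$. ∎

**(1.5) Lemma.** *For every $\varphi$, a fast classical randomized algorithm, given $b$, decides whether $\varphi(\mathbb F_q;b)$ is empty, and otherwise finds a point of it.*

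**Proof.** By (1.1), any fixed formula can be evaluated fast. Choosing the coordinates one at a time, and quantifying existentially over the remaining ones, we may assume $m=1$. If $c\ne0$ in Lemma 1.4, the set has noticeable density by (1.3), and we sample. If $c=0$, we test the points of $Z$. ∎

We shall always take $L$ minimal, as follows. The group
$$\Gamma_0=\{\gamma\in\Gamma: c(\sigma\gamma)=c(\sigma)\text{ for all }\sigma\in\Gamma^1\}$$
is normal in $\mathrm{Gal}(L/K)$. Replacing $L$ by the fixed field of $\Gamma_0$, we assume $\Gamma_0=1$.

Extend each irreducible representation of $\Gamma$ which is stable under conjugation by $\Gamma^1$ to a representation $\rho$ of $\mathrm{Gal}(L/K)$ with finite image. By the orthogonality relations on a coset, the characters of these $\rho$ form an orthonormal basis of the class functions on $\Gamma^1$. Writing $\mathrm{tr}_\rho(a)$ for the trace of Frobenius, we get
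$$1_A(a)=\sum_\rho c_\rho\,\mathrm{tr}_\rho(a)\qquad(a\notin Z).\tag{1.6}$$
The numbers $|c_\rho|$ depend only on a group of bounded order, an automorphism of it and a subset of it. Thus every nonzero $|c_\rho|$ is noticeable. Since $\Gamma_0=1$,
$$\bigoplus_{c_\rho\neq0}\rho\quad\text{is faithful on }\Gamma.\tag{1.7}$$

## 2. A chain of Fourier transforms

The transforms of this section are those of the Fourier expansion of Piatetski-Shapiro and Shalika [Sha], in the geometric form due to Drinfeld and Laumon [Dr, Lau1, FGKV]. We need them as isometries between finite-dimensional spaces, and as circuits.

Fix $r,n\ge1$. All bundles are on $\mathbb P^1$ over $\mathbb F_q$, and so are sums of line bundles. We identify the canonical bundle with $\mathcal O(-2\infty)$ by means of $dx$. For $1\le j\le r$ put $\mathcal M_j=\mathcal O(2(r-j)\infty)$.

Let $\mathcal B_j$ be the set of isomorphism classes of bundles of rank $j$ and degree $n+\sum_{i\le j}\deg\mathcal M_i$ whose summands all have degree at least $\deg \mathcal M_j$. This set is bounded, and we represent its members by split bundles. For $E\in\mathcal B_j$,
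$$\dim\mathrm{Hom}(\mathcal M_j,E)=n+j^2.\tag{2.1}$$
Let $\mathcal H_j$ be the space of $\mathrm{Aut}(E)$-invariant functions $f(E,s)$, where $E\in\mathcal B_j$ and $s\in\mathrm{Hom}(\mathcal M_j,E)$. We identify $f$ with the vector
$$\sum_{E,s}|\mathrm{Aut}\,E|^{-1/2}f(E,s)\,|E,s\rangle,\tag{2.2}$$
and give it the norm of this vector. For $\xi$ in the dual of $\mathrm{Hom}(\mathcal M_j,E)$, put
$$\hat f(E,\xi)=q^{-(n+j^2)/2}\sum_s f(E,s)\psi(\langle\xi,s\rangle).\tag{2.3}$$

Let $j<r$. By Serre duality, $\xi$ is an element of $\mathrm{Ext}^1(E,\mathcal M_{j+1})$, that is, the class of an exact sequence
$$0\longrightarrow\mathcal M_{j+1}\overset{i}\longrightarrow E'\longrightarrow E\longrightarrow0.\tag{2.4}$$
Here $E'\in\mathcal B_{j+1}$, since $H^1(E'\otimes\mathcal M_{j+1}^{-1}(-1))=0$. Define $\Phi_jf(E',i)=\hat f(E,\xi)$ for the pairs $(E',i)$ which occur in this way, and $\Phi_jf(E',i)=0$ for the others. This is well defined because $f$ is invariant.

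The sequences (2.4) with given $(E',i)$ form a torsor under $\mathrm{Aut}\,E$. Those with given $(E,\xi)$ form a torsor under $\mathrm{Aut}\,E'$, because $\mathrm{Hom}(E,\mathcal M_{j+1})=0$. Give each sequence the amplitude
$$\big(|\mathrm{Aut}\,E|\,|\mathrm{Aut}\,E'|\big)^{-1/2}\,\hat f(E,\xi).\tag{2.5}$$
Summing the squared absolute values of (2.5) in the two possible ways shows that $\Phi_j:\mathcal H_j\to\mathcal H_{j+1}$ is an isometry. The same count gives its adjoint:
$$\Phi_j^*f'(E,s)=q^{-(n+j^2)/2}\sum_\xi f'(E'_\xi,i_\xi)\,\psi(-\langle\xi,s\rangle).\tag{2.6}$$

It also gives a circuit. Apply the Fourier transform to the register $s$. Replace $|E,\xi\rangle$ by the uniform superposition over its $\mathrm{Aut}\,E'$-torsor, which yields the amplitudes (2.5). These are constant on the $\mathrm{Aut}\,E$-torsors. So we may run backwards the circuit which replaces $|E',i\rangle$ by the uniform superposition over its torsor, and we obtain $\Phi_jf$.

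Both replacements are fast. Extensions, quotients and splittings of bundles of bounded rank and degrees are computed by linear algebra of bounded size. We can thus compute deterministically a base point of each torsor. From any of its points we can recover the label of the torsor and the automorphism which carries the base point to it. Finally, $\mathrm{Aut}\,E$ has density $1-O(1/q)$ in the vector space $\mathrm{End}\,E$, and likewise for $E'$. The uniform superposition over this vector space therefore serves, with error $O(q^{-1/2})$. We have shown:

**(2.7) Proposition.** *The map $\Phi=\Phi_{r-1}\cdots\Phi_1:\mathcal H_1\to\mathcal H_r$ is an isometry, and it is implemented by a fast quantum circuit.*

For $r=1$, $\Phi$ is the identity.

## 3. The newform and its period

Fix $B\geq 1$, a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Let $\mathcal F$ be a geometrically irreducible lisse $\overline{\mathbb Q}_\ell$-sheaf on a dense open subset of $\mathbb P^1$, pure of weight $0$. Let $r$ be its rank and $N$ its Artin conductor, a divisor on $\mathbb P^1$. We assume $r\le B$ and $0<\deg N\le B$, and we take
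$$n=r(r+1)B.$$

For a place $v$, let $\alpha_v$ be the list of Frobenius eigenvalues on the inertia invariants, completed by zeros to length $r$. They have absolute value at most $1$ [De, 1.8.1]. Let $\lambda(D)$ be the coefficient of the $L$-function of $\mathcal F$ at the effective divisor $D$, and put $\mathrm{tr}_{\mathcal F}(a)=\lambda([a])$.

We use the following results.

**(3.1)** (Lafforgue [Laf, Théorème VI.9 and Ch. VII]) *There is a unitary cuspidal representation $\pi$ of $GL_r(\mathbb A_K)$ with the same local $L$- and $\varepsilon$-factors as $\mathcal F$ at every place.*

Lafforgue assumes that $\det\mathcal F$ has finite order. This holds after a constant twist, which is unitary because the weight is $0$.

**(3.2)** ([JPSS, Ma], and [Shi] at the unramified places) *Let $K_1(N)$ be the group of invertible integral adelic matrices with last row $(0,\dots,0,1)$ modulo $N$. Then $\pi$ has a nonzero $K_1(N)$-fixed vector $f_\pi$, and no nonzero $K_1(N-v)$-fixed vector for $v\in\mathrm{supp}\,N$. For an unramified additive character and a partition $\mu$ with $\mu_r=0$, its normalized local Whittaker function has the value $\delta^{1/2}(\varpi_v^\mu)\,s_\mu(\alpha_v)$ at $\varpi_v^\mu$.*

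Here $\delta$ is the modulus character of the Borel subgroup and $s_\mu$ is the Schur polynomial.

Attach to $g\in GL_r(\mathbb A_K)$ the bundle $E$ whose local sections are the row vectors $y\in K^r$ with $yg_v$ integral. Then $f_\pi$ is a function of pairs $(E,\epsilon)$, where $\epsilon=(0,\dots,0,1)g^{-1}$ is a nowhere vanishing section of $E|_N$. Define $\mathbf f\in\mathcal H_r$ by
$$\mathbf f(E,s)=\begin{cases}f_\pi(E,s|_N)&\text{if $s$ vanishes at no point of $N$,}\\0&\text{otherwise.}\end{cases}\tag{3.3}$$
This function of $s\in H^0(E)$ is periodic modulo $H^0(E(-N))$. We shall compute $\Phi^*\mathbf f$, bound $\|\mathbf f\|$, and describe the support of $\hat{\mathbf f}$.

Let $\mathbf D=(D_1,\dots,D_{r-1})$ be effective divisors, of degrees $d_j$. Put $\mathcal M_r^{\mathbf D}=\mathcal O$ and $\mathcal M_j^{\mathbf D}=\mathcal M_{j+1}^{\mathbf D}(2\infty+D_j)$. Starting from $E_1=\mathcal M_1^{\mathbf D}$, choose $\xi_j\in\mathrm{Ext}^1(E_j,\mathcal M^{\mathbf D}_{j+1})$ uniformly, and let $E_{j+1}$ be the extension it defines. Let $s_j:\mathcal M^{\mathbf D}_{j+1}(2\infty)\to\mathcal M_j^{\mathbf D}\to E_j$ and $s_r:\mathcal O\to E_r$ be the natural maps. Denote by $W(\mathbf D)$ the mean of
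$$f_\pi(E_r,s_r|_N)\prod_{j<r}\psi(-\langle\xi_j,s_j\rangle).$$
This is the Whittaker integral of $f_\pi$, taken one column at a time, at the diagonal matrix which defines the $\mathcal M_j^{\mathbf D}$. The twists by $2\infty$ account for the conductor of the additive character. By (3.2) we may scale $f_\pi$ so that
$$W(\mathbf D)=q^{-\frac12\sum_{j<r}(j^2+j(r-j)d_j)}\prod_v s_{\mu_v}(\alpha_v),\qquad \mu_{v,j}=\mathrm{ord}_v(D_j+\dots+D_{r-1}).\tag{3.4}$$
Iterating (2.6) gives $q^{\frac12\sum_{j<r}(n+j^2)}\,W(\mathrm{div}\,s,0,\dots,0)$. Hence
$$\Phi^*\mathbf f(E_1,s)=\lambda(\mathrm{div}\,s)\qquad(s\neq0).\tag{3.5}$$
For $r=1$, $f_\pi$ is a Hecke character and (3.5) is immediate.

Next let $S(e)$ be the sum of $|f_\pi(E,s|_N)|^2/|\mathrm{Aut}\,E|$ over all bundles $E$ of rank $r$ and degree $e+r(r-1)$, and all their nowhere vanishing sections $s$. For a line bundle $\mathcal M$ and a function $h$ of subbundle inclusions $i:\mathcal M\to E'$, counting exact sequences as in Section 2 and applying Parseval's identity gives
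$$\sum_{E',i}\frac{|h(E',i)|^2}{|\mathrm{Aut}\,E'|}
=\sum_E\frac{|\mathrm{Ext}^1(E,\mathcal M)|}{|\mathrm{Hom}(E,\mathcal M)|\,|\mathrm{Aut}\,E|}\sum_{s:\mathcal M(2\infty)\to E}\Big|\operatorname*{mean}_\xi\, h(E'_\xi,i_\xi)\psi(-\langle\xi,s\rangle)\Big|^2 .$$
Apply this $r-1$ times to $S(e)$. The terms $s=0$ vanish by cuspidality. A nonzero $s$ at rank $j$ has a zero divisor $D_j$, and defines a subbundle inclusion $\mathcal M(2\infty+D_j)\to E$. By Riemann–Roch, the ratio $|\mathrm{Ext}^1|/|\mathrm{Hom}|$ at rank $j$ is $q^{\,j^2+\sum_{i\le j}id_i}$. The product of these ratios cancels the square of the power of $q$ in (3.4). Thus
$$S(e)=\sum_{\mathbf D:\ \sum jd_j=e}\ \prod_v|s_{\mu_v}(\alpha_v)|^2 .$$
This is $0$ for $e<0$ and $O(q^e)$ for $0\le e\le n$.

If $\mathbf f(E,s)\ne0$, the zero divisor $Y$ of $s$ is disjoint from $N$. Replacing $E$ by $E(-Y)$ makes $s$ nowhere vanishing. It does not change $|f_\pi|$, since the central character is unitary. There are $O(q^z)$ effective divisors of degree $z$, so
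$$\|\mathbf f\|^2\le\sum_{z\ge0}O(q^z)\,S(n-rz)=O(q^n).\tag{3.6}$$

**(3.7) Lemma.** *Suppose $\hat{\mathbf f}(E,\xi)\ne0$. Then $N$ is the unique effective divisor $N'$ of least degree such that $\xi$ vanishes on $H^0(E(-N'))$.*

**Proof.** Write $E=\bigoplus\mathcal O(a_i)$ with $a_1\ge\dots\ge a_r$. We first recall the usual argument for the bounded support of cusp forms. Suppose $a_j-a_{j+1}\ge B$. Split $E=E^+\oplus E^-$ after the $j$-th summand. Then $H^1(\mathcal{H}om(E^-,E^+)(-N))=0$.

Represent $(E,\epsilon)$ by $g=g_0g_1$, with $g_0$ diagonal and $g_1$ in the maximal compact subgroup. Let $U$ be the unipotent radical corresponding to $\mathcal Hom(E^-,E^+)$. The vanishing of $H^1$ says that $U(\mathbb A_K)$ is generated by $U(K)$ and the $g_0$-conjugate of its principal congruence subgroup of level $N$. The principal congruence subgroup of $GL_r$ is normalized by $g_1$ and fixes $f_\pi$. So $f_\pi(ug)=f_\pi(g)$ for all $u\in U(\mathbb A_K)$, and $f_\pi(g)=0$ by cuspidality. This contradicts the hypothesis. All gaps are therefore less than $B$, and
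$$a_r\ge n/r-(r-1)B=2B.\tag{3.8}$$

By periodicity, $\xi$ vanishes on $H^0(E(-N))$. Let $v\in\mathrm{supp}\,N$. By (3.8), a coset of $H^0(E(-N+v))$ maps onto a fibre of $E|_N\to E|_{N-v}$, with fibres of equal size. The nowhere vanishing elements of that fibre, if there are any, correspond to one coset of $K_1(N-v)$ modulo $K_1(N)$. The sum of $f_\pi$ over them is zero by (3.2). Thus $\mathbf f(E,\cdot)$ has sum zero on every coset of $H^0(E(-N+v))$, and $\xi$ cannot vanish on this space.

Finally let $\xi$ vanish on $H^0(E(-N'))$, with $\deg N'\le B$. By (3.8), $H^1(E(-\max(N,N')))=0$. Hence
$$H^0(E(-N))+H^0(E(-N'))=H^0(E(-\min(N,N'))).$$
The preceding paragraph now forces $N'\ge N$. ∎

The condition on $N'$ is linear in the binary form which defines $N'$. So $N$ can be computed fast from $(E,\xi)$.

By a **flagged copy** of a vector $\zeta\in\mathbb C^{\mathbb F_q}$ we mean a state $\zeta\otimes|0\rangle+\zeta'\otimes|1\rangle$. If $|g|\le1$ and $g$ can be evaluated fast, a controlled rotation gives a flagged copy of $q^{-1/2}g$.

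**(3.9) Proposition.** *Fix $B$ and $\eta>0$. There is a fast algorithm which takes boundedly many flagged copies of $\zeta$ and returns a divisor, with the following property. For every $\mathcal F$ as above with*
$$\Big|\sum_{a\in\mathbb F_q}\zeta(a)\overline{\mathrm{tr}_{\mathcal F}(a)}\Big|\ge\eta\, q^{1/2},$$
*the output is the conductor of $\mathcal F$ with noticeable probability.*

**Proof.** Guess $r$ and take $n$ copies. Stop unless all flags are $0$ and the $n$ points $x_i$ are distinct. Sort the points. The state is symmetric, so the register holding the permutation is unentangled and may be discarded. Replace the sorted points by $\prod(x-x_i)$, erasing them by factoring. Multiply this polynomial by a scalar in uniform superposition over $\mathbb F_q^\times$.

Without renormalizing, we now hold the vector $f\in\mathcal H_1$ which equals $\sqrt{n!}\prod\zeta(x_i)$ when $\mathrm{div}\,s=\sum[x_i]$ with distinct $x_i\in\mathbb F_q$, and is zero elsewhere. Put $z(a)=\zeta(a)\overline{\mathrm{tr}_{\mathcal F}(a)}$. Then $\sum|z(a)|\le rq^{1/2}$ and $\sum|z(a)|^2\le r^2$. By (3.5),
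$$\langle\Phi f,\mathbf f\rangle=\frac1{\sqrt{n!}}\sum_{x_i\text{ distinct}}\ \prod_i z(x_i)=\frac1{\sqrt{n!}}\Big(\sum_a z(a)\Big)^n+O(q^{n/2-1}).$$

Apply $\Phi$ and then (2.3), measure $(E,\xi)$, and return the divisor of Lemma 3.7. By Cauchy–Schwarz, the outcome lies in the support of $\hat{\mathbf f}$ with probability at least $|\langle\Phi f,\mathbf f\rangle|^2/\|\mathbf f\|^2$. This is noticeable by (3.6). ∎

## 4. Wild ramification

Let $A=\varphi(\mathbb F_q;b)\subset\mathbb F_q$, let $L$ be its minimal cover, and let $\Sigma$ be the set of branch points. In this section we assume $\infty\notin\Sigma$.

Take $\zeta=q^{-1/2}1_A$. By (1.3) and (1.6), Proposition 3.9 applies to every $\rho$ with $c_\rho\ne0$ which is nontrivial on $\Gamma$. Such a $\rho$ has nonzero conductor, because $\mathbb P^1_k$ is simply connected. By (1.7), the supports of these conductors make up $\Sigma$. So we can find $\Sigma$ with noticeable probability. We now look for explicit substitutions which remove the ramification.

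A **chart** is a pair $(R,\beta)$, where $R\in\mathbb F_q[u]$ has bounded degree, $R'\ne0$, and $\beta\in k$ has bounded degree over $\mathbb F_q$. Let $\mathcal I$ be the absolute Galois group of $k((t))$. The substitution $x=R(\beta+t)$ defines a homomorphism $\mathcal I\to\Gamma$ up to conjugacy. We denote its image by $I(R,\beta)$. The chart **resolves** the point $R(\beta)$ if $I(R,\beta)=1$.

Write $\mathcal L(f)$ for the Artin–Schreier sheaf or character attached to $z^p-z=f$, normalized to have trace function $\psi(f)$ when $f$ is defined over $\mathbb F_q$. Every character of $\mathcal I$ of order $p$ is $\mathcal L(f)$ for some
$$f=f_\nu t^{-\nu}+f_{\nu-1}t^{-\nu+1}+\cdots,\qquad f_\nu\ne0,\quad \nu>0,\quad p\nmid\nu.\tag{4.1}$$
We shall make $f_\nu$ appear as a singular point of a Fourier transform. This is an instance of Laumon's stationary phase [Lau2], and we need only the following form of it.

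**(4.2)** ([Ka, §7.3]) *Let $\mathcal G$ be a geometrically irreducible middle extension sheaf on the affine $y$-line, pure of weight $0$, and not geometrically isomorphic to any $\mathcal L(zy)$, $z\in k$. Its normalized Fourier transform $\hat{\mathcal G}$ is a sheaf of the same kind. Moreover $\hat{\hat{\mathcal G}}\simeq[-1]^*\mathcal G$, and*
$$\mathrm{tr}_{\hat{\mathcal G}}(z)=-q^{-1/2}\sum_y\mathrm{tr}_{\mathcal G}(y)\psi(yz),\qquad
\dim\hat{\mathcal G}_z=\mathrm{Swan}_\infty(\mathcal G\otimes\mathcal L(zy))-\mathrm{rk}\,\mathcal G+a(\mathcal G),$$
*where $a(\mathcal G)$ is the degree of the finite part of the Artin conductor.*

For general $z$, tensoring with $\mathcal L(zy)$ replaces each slope at $\infty$ by its maximum with $1$. Therefore
$$\mathrm{rk}\,\hat{\mathcal G}=a(\mathcal G)+\sum_{\text{slopes at }\infty}\max(0,\text{slope}-1).$$
Applying this formula also to $\hat{\mathcal G}$ shows that the conductor of $\hat{\mathcal G}$ has degree at most $\mathrm{rk}\,\mathcal G+2\,\mathrm{rk}\,\hat{\mathcal G}$. If $\mathcal G\otimes\mathcal L(z_0y)$ has a slope less than $1$ at $\infty$, then the stalk dimension drops at $z_0$, so $\hat{\mathcal G}$ is ramified there.

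**(4.3) Lemma.** *Let $(R,\beta)$ be a given chart. Let $\chi$ be a character of $I(R,\beta)$ of order $p$, whose pullback to $\mathcal I$ is $\mathcal L(f)$ with $f$ as in (4.1). A fast algorithm with the oracle for $A$ returns $(\nu,f_\nu)$ with noticeable probability.*

**Proof.** Note that $p\le|\Gamma|$ is bounded. So is $\nu$, since the pullback of $L$ by $R$ is a bounded cover. We guess $\nu$. Let $w\in\mathbb F_q[u]$ be the minimal polynomial of $\beta$.

**Step 1. Tensor products.** The character $\chi$ need not occur in any of the representations in (1.6). But by (1.7) and the Burnside–Brauer theorem, it occurs in the restriction of some $\rho_1\otimes\dots\otimes\rho_h$, with $1\le h\le|\Gamma|$ and all $c_{\rho_j}\ne0$. We guess $h$. To reach this tensor product we query the oracle at $h$ polynomials which agree to high order at $\beta$.

There is a bounded $M$ such that changing $R$ modulo $w^M$ does not change the homomorphism $\mathcal I\to\Gamma$, up to conjugacy. Indeed, by Riemann–Roch, $L$ is generated by a root of some $G(x,z)\in k[x,z]$ which is monic in $z$ and of bounded degree. If $\Delta(x)$ is its discriminant, $\Gamma$ acts on the roots through elements of $\Delta^{-1}k[x,z]$. The order of $\Delta(R(\beta+t))$ is bounded. For $M$ large compared with this order, each root of $G(R(\beta+t),z)$ has a unique nearest root after the change. This matching commutes with both $\mathcal I$ and $\Gamma$.

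Choose $P=w^MP_0\in\mathbb F_q[u]$, where $P_0$ is squarefree and prime to $w$, $\deg P_0>\deg R$, and $\deg P$ is a bounded prime larger than $|\Gamma|$. Choose $\theta_1,\dots,\theta_h\in\mathbb F_q^\times$ at random, and put
$$R_j=R+\theta_jP.$$
Let $\tilde L$ be the compositum of the pullbacks of $L$ by the $R_j$. We claim that, with probability $1-O(1/q)$, its group over $k(u)$ is all of $\Gamma^h$.

This group projects onto each factor, because $\deg R_j$ is prime to $|\Gamma|$. Let $\alpha\in\Sigma$. The rational function $(\alpha-R)/P$ has a simple pole at some root of $P_0$, so it is separable. For all but boundedly many $\theta_j$, it therefore takes the value $\theta_j$ simply at some $u_0\in k$ with $P(u_0)\ne0$. Then $u_0$ is a simple zero of $R_j-\alpha$. For $j'\ne j$, we have $R_{j'}(u_0)\notin\Sigma$ for all but boundedly many $\theta_{j'}$.

The inertia group at $u_0$ is then an inertia group of $\alpha$, placed in the $j$-th factor alone. The conjugates of the inertia groups generate $\Gamma$, since $\mathbb P^1_k$ is simply connected. The claim follows.

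For a tuple $\boldsymbol\rho$ of $h$ representations from (1.6), put $\tau_{\boldsymbol\rho}=\bigotimes_j R_j^*\rho_j$ and $c_{\boldsymbol\rho}=\prod_j c_{\rho_j}$. By the claim, the $\tau_{\boldsymbol\rho}$ are geometrically irreducible and pairwise geometrically non-isomorphic. Outside a bounded set,
$$\prod_j1_A(R_j(u))=\sum_{\boldsymbol\rho}c_{\boldsymbol\rho}\,\mathrm{tr}_{\tau_{\boldsymbol\rho}}(u).\tag{4.4}$$
For the tuple $\boldsymbol\rho_0$ chosen at the start, $|c_{\boldsymbol\rho_0}|$ is noticeable, and the inertia representation of $\tau_{\boldsymbol\rho_0}$ at $\beta$ contains $\mathcal L(f)$.

**Step 2. Push-forward.** Let $T(u)=w(u)^{-\nu}$, a separable rational function. Choose $u_1\in\mathbb F_q$ at random. With probability $1-O(1/q)$, the point $y_1=T(u_1)$ is finite, $T$ is unramified over it, and its fibre contains no branch point of $\tilde L$. Let $\mathcal G_{\boldsymbol\rho}$ be the middle extension of
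$$T_*\big(\tau_{\boldsymbol\rho}\otimes\mathcal L(1/(u-u_1))\big).$$
It has finite monodromy, and bounded rank and conductor.

As an induced representation, $\mathcal G_{\boldsymbol\rho}$ is a sum of subspaces indexed by $T^{-1}(y_1)$, which the geometric Galois group permutes transitively. The inertia group at $y_1$ acts on the subspace $V$ indexed by $u_1$ through a nontrivial character, and trivially on the others. The projection onto $V$ thus lies in the image of its group algebra.

Every nonzero geometric subrepresentation therefore meets $V$. It contains $V$ by the irreducibility of $\tau_{\boldsymbol\rho}$, and so it is the whole space. Likewise, a geometric isomorphism between two of the $\mathcal G_{\boldsymbol\rho}$ must match the subspaces $V$, and so the $\tau_{\boldsymbol\rho}$. Hence the $\mathcal G_{\boldsymbol\rho}$ are geometrically irreducible and pairwise non-isomorphic. They are ramified at $y_1$, so (4.2) applies to them.

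Put $\mathcal G=\mathcal G_{\boldsymbol\rho_0}$ and
$$g(y)=\frac1{\deg T}\sum_{\substack{u\in\mathbb F_q\setminus\{u_1\}\\T(u)=y}}\psi\Big(\frac1{u-u_1}\Big)\prod_j1_A(R_j(u)).$$
Then $|g|\le1$, and $g$ can be evaluated fast. By (4.4), (1.3) and orthogonality,
$$\sum_y g(y)\overline{\mathrm{tr}_{\mathcal G}(y)}=\frac{c_{\boldsymbol\rho_0}}{\deg T}\,q+O(q^{1/2}).\tag{4.5}$$

**Step 3. Fourier transform.** Applying the Fourier transform to flagged copies of $q^{-1/2}g$ gives flagged copies of $\zeta(z)=q^{-1}\sum_y g(y)\psi(yz)$. By (4.2), (4.5) and Parseval's identity, Proposition 3.9 applies to $\zeta$ and $\hat{\mathcal G}$, once we know that $\hat{\mathcal G}$ is ramified.

At $\infty$, the inertia representation of $\mathcal G$ contains the representation induced from $\mathcal L(f)$ along the tame extension
$$y=T(\beta+t)=w'(\beta)^{-\nu}t^{-\nu}+\cdots$$
of degree $\nu$. Put $z_0=-f_\nu w'(\beta)^\nu$. Then $f+z_0T$ has a pole of order less than $\nu$, so the representation induced from $\mathcal L(f+z_0T)$ has slopes less than $1$. Thus $\hat{\mathcal G}$ is ramified at $z_0$. We find its conductor, guess $z_0$ among the points of the conductor, and solve for $f_\nu$. ∎

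**(4.6) Proposition.** *A fast algorithm with the oracle for $A$ returns, with noticeable probability, a bounded list of charts which resolve all points of $\Sigma$.*

**Proof.** Find $\Sigma$. For each $\alpha\in\Sigma$, start from the chart $(u,\alpha)$.

We modify a chart $(R,\beta)$ as follows. Let $M$ be bounded, and let $\tau(t)\in t\,k[t]$ have coefficients in a bounded extension of $\mathbb F_q$, with $\tau'\not\equiv0\bmod t^{M-1}$. Choose $\beta_1$ generating a bounded extension which contains $\beta$ and these coefficients. Let $w_1$ be its minimal polynomial. The substitution $u\mapsto\beta_1+t$ is an isomorphism
$$\mathbb F_q[u]/(w_1^M)\longrightarrow\mathbb F_q(\beta_1)[t]/(t^M),$$
since it is injective and the dimensions agree. So we can compute $Q\in\mathbb F_q[u]$ of bounded degree with
$$Q(\beta_1+t)\equiv\beta+\tau(t)\pmod{t^M}.$$
Then $(R\circ Q,\beta_1)$ is a chart over the same point. Its local field is obtained by substituting $\tilde t=Q(\beta_1+t)-\beta$ for $t$.

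Suppose the prime-to-$p$ part $e$ of $|I(R,\beta)|$ exceeds $1$. Take $\tau=t^e$ and $M=e+1$. This gives the unique tame extension of degree $e$, and $I(R,\beta)$ is replaced by its Sylow $p$-subgroup.

Suppose $I(R,\beta)$ is a nontrivial $p$-group. Take a character $\chi$ of order $p$, and find $(\nu,f_\nu)$ by Lemma 4.3. Choose $\omega$ with $\omega^\nu=f_\nu$, and take
$$\tau=\omega t^p\big(1+\nu^{-1}t^{(p-1)\nu}\big),\qquad M=p+p\nu.$$
Since $2(p-1)\ge p$, we get
$$f_\nu\tilde t^{-\nu}\equiv t^{-p\nu}-t^{-\nu}\pmod{k[[t]]}.$$
For $0<j<\nu$ we get
$$\tilde t^{-j}\equiv\omega^{-j}t^{-pj}\pmod{t^{-j}k[[t]]}.$$
Modulo elements $z^p-z$, the first expression vanishes, and the second has a pole of order at most $j$. So in the new chart $\chi$ is either trivial or given by (4.1) with a smaller $\nu$. After at most $\nu$ such modifications it is trivial, and the inertia group has become smaller.

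The group can shrink at most $\log_2|\Gamma|$ times. Each reduction starts from a chart of bounded size and takes boundedly many steps. The algorithm guesses which case occurs, the value of $e$, and when to stop. ∎

## 5. The learning theorem

We first show that the charts leave only boundedly many possibilities for $A$, and that these can be listed.

Let $\mathcal R$ consist of the polynomials in the charts of Proposition 4.6, together with $u$ and $1/u$. Let $K_0$ be the splitting field over $k(x)$ of the equations $R(u)=x$, for $R\in\mathcal R$. It is a bounded cover.

Fix a bounded integer $B_1$, to be specified below. Let $K_1$ be the compositum of the unramified extensions of $K_0$ of degree at most $B_1!$. The fundamental group of a smooth proper curve of genus $g$ over $k$ has $2g$ topological generators [SGA1, Exp. X]. So $K_1$ is again a bounded cover. The algorithm does not compute $K_0$ or $K_1$.

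Let $G\in\mathbb F_q[x,z]$ be monic in $z$, with nonzero discriminant and total degree at most $B_1$. Call $G$ **admissible** if for every $\alpha\in\mathbb P^1(k)$ there are $R\in\mathcal R$ and $\beta\in k$ such that $R(\beta)=\alpha$ and $G(R(\beta+t),z)$ splits over $k((t))$. Put
$$V(G)=\{a\in\mathbb F_q: G(a,z)\text{ has a root in }\mathbb F_q\}.$$

**(5.1) Lemma.**

*a) Admissibility is a first-order condition on the coefficients of $G$ and of the members of $\mathcal R$.*

*b) The sets $V(G)$ with $G$ admissible fall into boundedly many classes under closeness.*

*c) For suitable $B_1$, the set $A$ is close to a union of at most $B_1$ sets $V(G)$ with $G$ admissible.*

**Proof.** a) If $R(\beta)=\infty$, replace $z$ by $t^{-B_1}z$ and multiply by a power of $t$. In all cases we then have a monic polynomial over $k[[t]]$, whose discriminant has order less than some bounded $M$. By Hensel's lemma it splits if and only if it is congruent modulo $t^{2M}$ to a product of monic linear factors. So admissibility is a first-order condition over $k$. By quantifier elimination for algebraically closed fields it is quantifier-free, uniformly in the characteristic. The formula depends on the number and degrees of the members of $\mathcal R$, for which there are boundedly many choices.

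b) Since $K_0/k(x)$ is Galois, each of its completions over $\alpha$ contains a copy of every field $k((t))$ given by $x=R(\beta+t)$ with $R\in\mathcal R$ and $R(\beta)=\alpha$. So an admissible $G$ splits over every completion of $K_0$. Its splitting field over $K_0$ is therefore unramified, and lies in $K_1$. Outside a bounded set, membership in $V(G)$ is thus decided by the Frobenius class in $K_1$. There are boundedly many sets of such classes.

c) For $\sigma\in\Gamma^1$, let $L^\sigma$ be its fixed field. This is an extension of $K$ of degree $|\Gamma|$, with constant field $\mathbb F_q$ and $L^\sigma k=L$. It has a rational place over an unramified $a\in\mathbb F_q$ exactly when $\sigma\in\mathrm{Fr}_a$.

By Riemann–Roch, $L^\sigma$ has a generator which is integral over $\mathbb F_q[x]$ and has poles of bounded order. Its minimal polynomial $G_\sigma$ has bounded total degree. Take $B_1$ larger than this degree and than $|\Gamma|$. The splitting field of $G_\sigma$ over $k(x)$ is $L$. So $G_\sigma$ is admissible: use the charts at the points of $\Sigma$, and $u$ or $1/u$ elsewhere. By Lemma 1.4, $A$ is close to the union of the $V(G_\sigma)$ with $c(\sigma)=1$. ∎

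**(5.2) Proposition.** *Let $m=1$. A fast algorithm with the oracle for $A=\varphi(\mathbb F_q;b)$ returns, with noticeable probability, parameters $b'$ such that $\varphi(\mathbb F_q;b')$ is close to $A$.*

**Proof.** Make the change of variable $x\mapsto x_0+1/x$ in both $A$ and $\varphi$, where $x_0\in\mathbb F_q$ is random and known. With probability $1-O(1/q)$ the new cover is unramified at $\infty$. We then obtain $\mathcal R$ from Proposition 4.6.

Let $\Theta$ be the set of $b'$ for which $\varphi(\mathbb F_q;b')$ is close to a union of at most $B_1$ sets $V(G)$ with $G$ admissible. By (1.2) and Lemma 5.1 a), it is defined by a formula whose parameters we know. By c), it contains $b$. By b), the sets defined by its members fall into boundedly many classes.

Use Lemma 1.5 repeatedly to find a member of $\Theta$ whose set is not close to any of those found before. This ends after boundedly many steps, with a representative of each class. Guess one of them. ∎

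We pass to several variables by restriction to random lines, as in the local decoding of polynomials.

**(5.3) Theorem.** *There is an absolute constant $C$ with the following property. For every formula $\varphi(x_1,\dots,x_m;y_1,\dots,y_l)$ in the language of rings there are a constant $C_\varphi$ and a quantum algorithm such that, given any finite field $\mathbb F_q$ and the oracle for $A=\varphi(\mathbb F_q;b)$, with $b\in\mathbb F_q^l$ unknown:*

*a) the algorithm makes at most $C_\varphi$ queries and runs in time at most $C_\varphi(\log q)^C$;*

*b) with probability at least $9/10$, it returns $b'\in\mathbb F_q^l$ such that $\varphi(\mathbb F_q;b')$ and $A$ differ in at most $C_\varphi q^{m-1}$ points.*

**Proof.** Choose $u_j,v_j\in\mathbb F_q^m$ independently and uniformly, for $0\le j\le l$. For each $j$, the points $u_j+tv_j$ with $t\in\mathbb F_q$ are uniform and pairwise independent.

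Suppose $\varphi(\mathbb F_q;b')$ is not close to $A$. By (1.2), their symmetric difference has density at least some noticeable $\kappa$. By Chebyshev's inequality, a given line meets it for fewer than $\kappa q/2$ values of $t$ with probability $O(1/q)$. This happens for all $l+1$ lines with probability $O(q^{-l-1})$. There are $q^l$ values of $b'$. So, with probability $1-O(1/q)$, every $b'$ whose set is close to $A$ on all our lines defines a set close to $A$.

Apply Proposition 5.2 on each line, to the formula
$$\varphi_1(t;u,v,y)=\varphi(u+tv;y).$$
With noticeable probability we get parameters $w_0,\dots,w_l$ such that $\varphi_1(\mathbb F_q;w_j)$ is close to $\varphi_1(\mathbb F_q;u_j,v_j,b)$ for every $j$. By (1.2) and Lemma 1.5, we can then find $b'$ such that $\varphi_1(\mathbb F_q;u_j,v_j,b')$ is close to $\varphi_1(\mathbb F_q;w_j)$ for every $j$. Such a $b'$ exists, since $b$ is one. Thus with noticeable probability $\varphi(\mathbb F_q;b')$ is close to $A$.

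Repeat all this a bounded number of times, so that some candidate is correct with probability at least $0.99$. Compare each candidate with the oracle at $n_0$ random points, and return one which shows no disagreement. A correct candidate passes with probability $1-O(n_0/q)$. An incorrect one passes with probability at most $(1-\kappa)^{n_0}$. A bounded $n_0$ gives the assertion. ∎

**(5.4) Examples.** Take for $y$ the coefficients of a system of polynomials in $(x,z)$, with a bounded number of equations and variables and with bounded degrees. From an oracle telling for which $x$ the system is solvable in $z$, the theorem produces a system of the same shape with the same answers, outside a fraction $O(1/q)$ of the $x$. This covers the images of unknown polynomial maps and the reducibility of unknown families of polynomials. It holds whatever the Galois groups are, and in particular when $p$ divides their order.

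The problem of [RS] is the tame case with $\Gamma=\mathbb Z/2$. Take $q$ odd and the formula "$f$ is squarefree and $f(x)$ is a nonzero square", with $f$ monic of fixed positive degree. By Weil's bound, distinct squarefree $f$ define sets which are not close. So the output is $f$ itself.

**(5.5) Remark.** The error $O(q^{m-1})$ cannot be replaced by $o(q^{m-1})$. For the formula $x_1=y$ this would require finding $b$, which takes $\Omega(q^{1/2})$ quantum queries [BBBV].

**(5.6) Remark.** The algorithm tolerates an oracle which is wrong on an arbitrary set of density $\eta$, for $\eta$ small in terms of $\varphi$. Apart from the final tests at uniform points, it uses the oracle only to prepare boundedly many flagged copies. In each of them, a point of the line affects boundedly many amplitudes before any Fourier transform is applied. By Markov's inequality, with probability $1-O(\eta^{1/2})$ every line used has at most $\eta^{1/2}q$ wrong points. Each copy then changes by $O(\eta^{1/4})$ in norm, and the probability of success drops by $O(\eta^{1/4})$.
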